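\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbf Z}\newcommand{\Q}{\mathbf Q}\newcommand{\F}{\mathbf F}
\newcommand{\cO}{\mathcal O}\newcommand{\cS}{\mathcal S}
\newcommand{\cL}{\mathcal L}\newcommand{\cH}{\mathcal H}
\newcommand{\ol}{\overline}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Pic}{Pic}\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\End}{End}\DeclareMathOperator{\tr}{tr}
\title[Heegner cycles of arbitrary conductor]{Generalised Heegner cycles modulo $p$ in ring class fields of arbitrary conductor}
\author{Claude}
\date{Autonomous unpublished manuscript}

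\begin{document}
\maketitle

\begin{abstract}
Generalised Heegner cycles are known to be non-trivial modulo $p$ in anticyclotomic towers, where the conductor runs through the powers of one prime. We let the conductor run through all integers prime to a fixed one. We prove that every large conductor carries a new Abel-Jacobi class modulo $p$, and that for most conductors $c$ the classes span modulo $p$ a space of dimension at least a power of $c$. The prime $p$ may be split, inert or ramified. We prove the analogous statements for toric periods on definite quaternion algebras.
\end{abstract}

\tableofcontents

\section{Introduction}

A self-dual $L$-function with root number $-1$ vanishes at its centre. The conjectures of Beilinson, Bloch and Kato attribute this zero to an algebraic cycle with non-zero $p$-adic Abel-Jacobi image. For the convolution of a newform with a Hecke character of an imaginary quadratic field, the candidate is the generalised Heegner cycle of \cite{BDP}. Twisting by a ring class character of conductor prime to the level preserves the root number, so new cycles are expected at every conductor.

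For conductors which are powers of a fixed prime, non-triviality modulo $p$ is due to Cornut and Vatsal in weight two and to Burungale in higher weight (\cite{C}, \cite{V}, \cite{Bu1}, \cite{Bu2}). The present article starts from \cite{Bu2} and treats conductors with any number of prime factors.

Let $K$ be an imaginary quadratic field of discriminant $D_K$. Let $f$ be a newform of weight $r+2\geq2$ on $\Gamma_1(N)$, with $N\geq5$. Let $p$ be a prime, and let $\cO$ be the ring of integers of a finite extension of $\Q_p$ containing $K$ and the Hecke field. Write $\varpi$ for a uniformiser and $\ol\rho_f$ for the residual representation. We assume the following.

\medskip
\noindent(H1) There is an ideal $\mathfrak N\subset\cO_K$ with $\cO_K/\mathfrak N\simeq\Z/N$.

\noindent(H2) The prime $p$ is odd, $p\nmid N$ and $p>r$.

\noindent(irr) The restriction of $\ol\rho_f$ to $\Gal(\ol\Q/\Q^{ab})$ is absolutely irreducible.
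\medskip

If $f$ has no complex multiplication, then (H2) and (irr) hold for almost all $p$.

Let $L$ be the ray class field of $K$ modulo $\mathfrak N$. An elliptic curve $A$ with multiplication by $\cO_K$ and a generator of $A[\mathfrak N]$ define a point of $Y_1(N)(L)$. For $c$ prime to $ND_K$, let $L_c/L$ be the field of definition of the cyclic subgroups of $A$ of order $c$. It contains the ring class field of conductor $c$, and
$$\Gal(L_c/L)=H_c:=(\cO_K/c)^\times/(\Z/c)^\times .$$
A character of $H_c$ is \emph{primitive} if it factors through no $H_{c/\ell}$, for $\ell$ a prime dividing $c$.

Fix $0\leq j\leq r$. Each cyclic subgroup $C\subset A$ of order $c$ has a generalised Heegner class
$$z_C\in H^1(L_c,T_j).$$
Here $T_j$ is a lattice in a twist of the Galois representation of $f$ (see \S5.1). A bar denotes reduction modulo $\varpi$. Write $z_c=z_C$ for one subgroup $C$ such that $\End(A/C)$ has conductor $c$, and put
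$$z_\chi=\sum_{\sigma\in H_c}\chi(\sigma)^{-1}\sigma z_c .$$

Fix an auxiliary prime $q\nmid 2NpD_K$ whose Frobenius in the compositum of $K(\mu_{Np})$ and the field cut out by $\ol\rho_f$ is a complex conjugation. Such primes have positive density. Put $M=2NpqD_K$.

\begin{thmA}
Assume (H1), (H2) and (irr). For all but finitely many $c$ prime to $M$, the following hold.
\begin{enumerate}
\item The class $\ol z_c$ is not a sum of classes defined over the fields $L_{c/\ell}$, $\ell\mid c$.
\item There is a primitive character $\chi$ of $H_c$ such that $z_\chi$ is non-torsion.
\item If $p\nmid |H_c|$, then $\chi$ can be chosen so that $z_\chi$ is non-zero modulo $\varpi$.
\end{enumerate}
\end{thmA}

The second result is quantitative. Let $\cH_c$ be the $\ol\F_p$-span of the classes $\ol z_C$, as $C$ runs through the cyclic subgroups of order $c$.

\begin{thmB}
Assume (H1), (H2) and (irr). There is a constant $C_0$ with the following property. Let $c=dm$ be prime to $M$, with $d$ square-free, $(d,m)=1$ and $m\geq C_0d^5$. Then
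$$\dim\cH_c\geq\prod_{\ell\mid d}\frac{\ell-1}2 .$$
In particular, among the integers $c$ prime to $M$, those with $\dim\cH_c<c^\epsilon$ have upper density $O(\epsilon)$. For square-free $c$ whose prime factors are $c^{o(1)}$, we have $\dim\cH_c\geq c^{1/6-o(1)}$.
\end{thmB}

There is a counterpart for root number $+1$. Let $R$ be an Eichler order in a definite quaternion algebra $B$, and let $K\subset B$ satisfy $K\cap R=\cO_K$. Let $\varphi:B^\times\backslash\widehat B^\times/\widehat R^\times\to\cO$ be a Hecke eigenform which is non-zero modulo $\varpi$. Let $\cO_c\subset\cO_K$ be the order of conductor $c$, and let $h_c$ be a Gross point of conductor $c$ (see \S3.3). For a primitive character $\chi$ of $\Pic(\cO_c)$, put
$$P(\chi)=\sum_{\sigma\in\Pic(\cO_c)}\chi(\sigma)\varphi(\sigma h_c).$$
The formula of Gross and Waldspurger expresses the twisted central $L$-value in terms of $P(\chi)P(\chi^{-1})$ (see \cite{CST}).

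\begin{thmC}
Suppose that the residual representation attached to $\varphi$ satisfies (irr). Let $c$ run through the integers prime to $2pD_K\operatorname{disc}(R)$ with $p\nmid |\Pic(\cO_K)|\cdot|H_c|$.
\begin{enumerate}
\item For all but finitely many $c$, there is a ring class character $\chi$ of conductor exactly $c$ such that $P(\chi)$ is a $p$-adic unit.
\item If $c=dm$ is as in Theorem B, with $C_0$ now depending on $\varphi$, then $P(\chi)$ is a unit for at least $\prod_{\ell\mid d}(\ell-2)$ ring class characters of conductor dividing $c$.
\end{enumerate}
\end{thmC}

These results fall short of what is expected, namely that almost all characters are non-vanishing modulo $p$. Theorem B gives no growth when $c$ is prime. The cycles are treated on modular curves only, and not on the Shimura curves of \cite{Bu2}.

The proofs run as follows. Reduction at $q$ turns the classes $\ol z_C$ into the values of one function $\varphi$ on a definite Shimura set. This step, and the use of Ihara's theorem in it, follow Cornut and Vatsal. If $\ol z_c$ came from smaller conductors, then a family of alternating sums of $2^{\omega(c)}$ values of $\varphi$ would vanish, where $\omega(c)$ is the number of prime factors of $c$. In a tower the sums have bounded length, and one shows that their terms are independent, by Ratner's theorem or by Chai-Oort rigidity. For general $c$ this is impossible: $2^{\omega(c)}$ can be far larger than $\log c$, and then there are too few points for the terms to be independent.

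We instead follow the bias of the sum while the primes are added one at a time. Each prime essentially squares the bias, with an error that does not depend on the level already accumulated (Lemma 3.1). The largest prime is then used to pass from the whole Shimura set to the given CM point. For Theorem B we prescribe the character at the primes dividing $d$. This produces a non-zero function of level $d$, and the Hecke points of degree $m$ are numerous enough to meet its support.

In characteristic zero, power lower bounds for class group twists are due to Michel-Venkatesh \cite{MV} and Templier \cite{T}. They rest on archimedean estimates which have no meaning modulo $p$. Burungale-Hida-Tian \cite{BHT} show that the number of twists which are non-zero modulo $p$ tends to infinity in horizontal families. For Dirichlet $L$-values a power bound is due to Burungale-Sun \cite{BS}. We do not know of an earlier power bound modulo $p$ for Heegner classes outside towers. Horizontal equidistribution of Heegner points is studied in \cite{JK} and \cite{Z}. Squaring a bias by differencing is a familiar device in the theory of Gowers norms, and the covering argument of \S3.3 is the usual diameter bound for Ramanujan graphs \cite{LPS}.

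Section 2 collects facts about definite Shimura sets. Section 3 proves the independence statements. Theorem C is deduced in \S4, and Theorems A and B in \S5.

\medskip
\noindent{\bf Notation.} The letter $\ell$ denotes a prime, and $\tau(m)$ is the number of divisors of $m$. For $x\in\F_p$ we put $e(x)=\exp(2\pi ix/p)$.

\section{Definite Shimura sets}

This section fixes notation for Hecke orbits and recalls the spectral input.

\subsection{Setup}
Let $B$ be a definite quaternion algebra over $\Q$. The space $X=B^\times\backslash\widehat B^\times$ is compact. Let $\mu$ be its invariant probability measure, and write $(h\cdot\psi)(x)=\psi(xh)$.

Let $S$ be a finite set of primes containing $2$, $p$ and the primes ramified in $B$. For $\ell\notin S$ identify $B_\ell$ with $M_2(\Q_\ell)$ and put $U_\ell=\GL_2(\Z_\ell)$. Fix a compact open subgroup $U=U_S\prod_{\ell\notin S}U_\ell$.

The reduced norm gives a surjection $\nu:X\to\widehat\Z^\times$. The fibres of $X\to\widehat\Z^\times/\nu(U)$ are called \emph{components}. They are finite in number, have equal measure, and are permuted by right translations. A compact open subgroup $U'$ is \emph{full} if $\nu(U')=\nu(U)$.

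\begin{defn}
A function $\varphi$ on $X/U$, with values in an $\ol\F_p$-vector space, is \emph{non-degenerate} if it is non-constant on every component.
\end{defn}

\subsection{Spheres and boxes}
For $m$ prime to $S$, let $\cS(m)$ be the set of cyclic subgroups of order $m$ in $(\Q/\Z)^2$. We identify the subgroup $h\widehat\Z^2/\widehat\Z^2$, for $h\in\prod_{\ell\mid m}\GL_2(\Q_\ell)$, with the coset $hU$. Then $\cS(m)=\prod_{\ell^n\|m}\cS(\ell^n)$. The group $U_\ell$ acts doubly transitively on $\cS(\ell)=\mathbf P^1(\F_\ell)$.

An element $y\in\cS(\ell^n)$ has a \emph{parent} $\ell y\in\cS(\ell^{n-1})$ and a \emph{branch} $\ell^{n-1}y\in\cS(\ell)$. Two distinct elements with the same parent are \emph{siblings}. The elements with parent $wU$ are among the $\ell+1$ cosets $wy$, $y\in\cS(\ell)$. All of these occur if $n=1$, and all but one if $n\geq2$.

A \emph{box} in $\cS(c)$ is a product, over $\ell^n\|c$, of pairs of siblings in $\cS(\ell^n)$. The alternating sum of a function over a box is defined up to sign. Put
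$$\alpha_\ell=\operatorname{diag}(\ell^{-1},1),\qquad \alpha'_\ell=\operatorname{diag}(1,\ell^{-1})\qquad\text{in }\GL_2(\Q_\ell),$$
and define $D_\ell\psi=\alpha_\ell\cdot\psi-\alpha_\ell'\cdot\psi$. For square-free $d$ put $D_d=\prod_{\ell\mid d}D_\ell$.

Let $d$ be the radical of $c$. By double transitivity, every box in $\cS(c)$ has the form $w\prod_{\ell\mid c}\{\alpha_\ell,\alpha'_\ell\}$, where $w\in\prod_{\ell\mid c}\GL_2(\Q_\ell)$ and $wU\in\cS(c/d)$. For $\varphi$ on $X/U$ and $g\in X$,
\begin{equation}\label{box}
\text{the alternating sum of $y\mapsto\varphi(gy)$ over this box is }\pm D_d\varphi(gw).
\end{equation}
The function $D_d\varphi$ is invariant under a full subgroup, since it is fixed by the diagonal matrices in $U_\ell$ for $\ell\mid d$.

\subsection{Spectral bounds}
Let $E$ be the orthogonal projection of $L^2(X)$ onto the functions factoring through $\nu$, and let $L^2_0=\ker E$. The projection commutes with translations. So if $F$ is invariant under a full subgroup, then on each component $EF$ is the mean of $F$ there.

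For $F$ invariant under $\prod_{\ell\mid m}U_\ell$, let $A_mF(x)$ be the average of $F(xy)$ over $y\in\cS(m)$. By the Jacquet-Langlands correspondence and the Ramanujan bound in weight two, $L^2_0$ is tempered at every $\ell\notin S$. We use two standard consequences (see \cite{COU}).

\medskip
\noindent(Sp1) For $F\in L_0^2$ with the required invariance,
$$\|A_\ell F\|\leq\frac{2\sqrt\ell}{\ell+1}\|F\|,\qquad \|A_mF\|\leq\frac{\tau(m)}{\sqrt m}\|F\|.$$
(Sp2) Let $S'$ be a finite set of primes disjoint from $S$, and let $F,F'\in L_0^2$. Then $\langle w\cdot F,F'\rangle\to0$ as $w\in\prod_{\ell\in S'}\GL_2(\Q_\ell)$ tends to infinity modulo the centre.

\subsection{Eigenforms}
Put $T_\ell\varphi(x)=\sum_{y\in\cS(\ell)}\varphi(xy)$.

\begin{lm}\label{eigen}
Let $\varphi\neq0$ be a function on $X/U$ with values in an $\ol\F_p$-vector space. Suppose that $T_\ell\varphi=a_\ell\varphi$ for all $\ell\notin S$, where $a_\ell=\tr\ol\rho(\mathrm{Frob}_\ell)$ for a two-dimensional representation $\ol\rho$ satisfying (irr). Then $\varphi$ is non-degenerate.
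\end{lm}

\begin{proof}
Choose a multiple $n$ of $p$ such that $\nu(U)$ contains the units congruent to $1$ modulo $n$. The image $\Gamma$ of $\Gal(\ol\Q/\Q(\mu_n))$ spans the algebra of $2\times2$ matrices, and so does each of its cosets. By Chebotarev's theorem, every invertible class modulo $n$ therefore contains a prime $\ell\notin S$ with $a_\ell\neq0$.

If $\varphi$ is non-zero somewhere on a component $Z$, then for such $\ell$ it is non-zero somewhere on $Z\alpha_\ell$. Hence $\varphi$ vanishes identically on no component.

Suppose that $\varphi$ is constant on a component. Then $a_\ell=\ell+1=2$ for $\ell\equiv1\pmod n$. So $\tr((\gamma-1)\gamma')=0$ for all $\gamma,\gamma'\in\Gamma$. This forces $\Gamma=1$, which is absurd.
\end{proof}

\section{Independence}

Throughout this section $\varphi$ is non-degenerate and $c,d,m$ are prime to $S$. Constants may depend on $U$ and $\varphi$.

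\subsection{Contraction of the bias}
Let $\psi:X\to\F_p$ be locally constant and let $Z$ be a component. Put
$$t(\psi,Z)=1-\Big|\frac1{\mu(Z)}\int_Ze(\psi)\,d\mu\Big|.$$
This number lies in $[0,1]$. It is positive exactly when $\psi$ is non-constant on $Z$.

\begin{lm}\label{contract}
Let $\ell\notin S$. Suppose that $\psi$ is invariant under $U_\ell$ and under a full subgroup. With $t=t(\psi,Z\alpha_\ell)$, we have
$$t(D_\ell\psi,Z)\geq\min\Big(\frac12,\ \frac{(\ell-1)^2}{\ell(\ell+1)}\,t(2-t)\Big).$$
\end{lm}

\begin{proof}
Let $Z'=Z\alpha_\ell$ and $F=e(\psi)1_{Z'}$. Write $F=\beta1_{Z'}+F_0$, where $\beta$ is the mean of $F$ on $Z'$. Then $F_0\in L^2_0$, $|\beta|=1-t$ and $\|F_0\|^2=(1-|\beta|^2)\mu(Z)$. We have $A_\ell F=\beta1_Z+A_\ell F_0$, and the two terms are orthogonal. By (Sp1),
\begin{equation}\label{one}
1-\frac{\|A_\ell F\|^2}{\mu(Z)}\geq\Big(1-\frac{4\ell}{(\ell+1)^2}\Big)(1-|\beta|^2)=\frac{(\ell-1)^2}{(\ell+1)^2}\,t(2-t).
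\end{equation}

Let $I$ be the mean of $e(D_\ell\psi)$ on $Z$. By double transitivity, $I$ is the mean on $Z$ of $F(xy)\ol{F(xy')}$ for any distinct $y,y'\in\cS(\ell)$. Expanding the square gives
$$\frac{\|A_\ell F\|^2}{\mu(Z)}=\frac1{\ell+1}+\frac{\ell}{\ell+1}I .$$
So $I$ is real and $I\geq-1/\ell\geq-1/2$. By \eqref{one}, $1-I\geq\frac{(\ell-1)^2}{\ell(\ell+1)}t(2-t)$. Since $t(D_\ell\psi,Z)=1-|I|$, the lemma follows.
\end{proof}

The estimate does not involve the level of $\psi$, so it can be iterated indefinitely.

\begin{prop}\label{bias}
There is $\delta>0$ such that, for every square-free $d$ and every component $Z$, some $\F_p$-linear form $\lambda$ on the target of $\varphi$ satisfies
$$t(\lambda\circ D_d\varphi,Z)\geq\delta .$$
In particular, $D_d\varphi$ vanishes identically on no component.
\end{prop}

\begin{proof}
For each component $Z$ choose $\lambda_Z$ such that $\lambda_Z\circ\varphi$ is non-constant on $Z$. Choose $0<\delta_0\leq1/2$ with $t(\lambda_Z\circ\varphi,Z)\geq\delta_0$ for all $Z$. Given $d$ and $Z$, let $\lambda$ be the form attached to the component $Z\prod_{\ell\mid d}\alpha_\ell$.

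Apply Lemma \ref{contract} to the primes dividing $d$ in turn. A lower bound $s\leq1/2$ before a step gives the lower bound
$$\min\Big(\frac12,\ \frac{3(\ell-1)^2}{2\ell(\ell+1)}\,s\Big)$$
after it. This is at least $s$ for $\ell\geq11$, and at least $s/2$ for $\ell=3,5,7$. So $\delta=\delta_0/8$ works.
\end{proof}

\subsection{Boxes around a given point}
Suppose that for each $\ell\notin S$ we are given a subset $\Omega_\ell\subset\cS(\ell)$ omitting at most two elements. Let $\Omega(c)\subset\cS(c)$ be the set of elements whose branch at each $\ell\mid c$ lies in $\Omega_\ell$. As $c$ is odd, $\Omega(c)$ contains a box.

\begin{thm}\label{boxes}
There is $c_0$ such that for every $c>c_0$ and every $g\in X$, the function $y\mapsto\varphi(gy)$ has a non-zero alternating sum over some box contained in $\Omega(c)$.
\end{thm}

\begin{proof}
Suppose that all these sums vanish. Let $P$ be the largest prime factor of $c$. We first bound $P$, and then $c$.

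\medskip
\noindent{\bf Step 1.} Write $c=c'P^n$ with $P\nmid c'$, and let $d'$ be the radical of $c'$. Fix a box $\Box'$ in $\cS(c')$, with associated element $w'$. Put $\psi=w'\cdot D_{d'}\varphi$. This function is invariant under $U_P$ and under a full subgroup.

Let $W$ be the set of $u\in U$ such that $u\Box'\subset\Omega(c')$. By double transitivity, the proportion of $U$ occupied by $W$ is at least
$$\prod_{3\leq\ell<P}\frac{(\ell-1)(\ell-2)}{(\ell+1)\ell}\gg(\log P)^{-4}.$$
Since $X/U$ is finite, $\mu(gW)\gg(\log P)^{-4}$.

Let $u\in W$, and let $y,y'$ be siblings in $u^{-1}\Omega(P^n)$. Then $u(\Box'\times\{y,y'\})$ is a box in $\Omega(c)$. Our assumption gives
\begin{equation}\label{equal}
\psi(guy)=\psi(guy').
\end{equation}

Let $Z'$ be the component of $g\alpha_P^n$. Apply Proposition \ref{bias} to $d'$ and $Z'w'$. We obtain $\lambda$ such that $F=e(\lambda\circ\psi)1_{Z'}$ has the form
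$$F=\beta1_{Z'}+F_0,\qquad |\beta|\leq1-\delta,\quad F_0\in L_0^2,\quad\|F_0\|\leq1 .$$

Let $x=gu$ with $u\in W$, and let $z\in u^{-1}\Omega(P^{n-1})$. These $z$ form at least half of $\cS(P^{n-1})$. (For $n=1$ this set is a single point.) By \eqref{equal}, at least $P-1$ of the $P+1$ numbers $F(xzy)$, $y\in\cS(P)$, are equal. All of them have modulus $1$. Thus $|A_PF(xz)|\geq1-4/(P+1)$.

If $P\geq8/\delta$, it follows that $|A_PF_0(xz)|\geq\delta/2$. Averaging over $z$ and integrating over $x$, we get from (Sp1)
$$\frac{\delta^2}8\,\mu(gW)\leq\|A_PF_0\|^2\leq\frac4P .$$
Hence $P\ll(\log P)^4$. So $P\leq P_0$ for a constant $P_0$.

\medskip
\noindent{\bf Step 2.} The radical $d$ of $c$ now lies in a finite set. Let $U'\subset U$ consist of the elements congruent to $1$ modulo every $\ell\leq P_0$ outside $S$. This subgroup preserves $\Omega(c)$. Choose a box in $\Omega(c)$, with associated element $w$. By \eqref{box}, $D_d\varphi$ vanishes on $gU'w$.

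Let $F$ be the indicator function of the support of $D_d\varphi$, and let $F'$ be that of $gU'$. Then $\langle w\cdot F,F'\rangle=0$. Only finitely many pairs $(F,F')$ can occur. By Proposition \ref{bias}, $EF$ is bounded below on $X$ by a positive constant. Hence $\langle w\cdot EF,EF'\rangle\gg1$, and so
$$|\langle w\cdot(F-EF),F'-EF'\rangle|\gg1 .$$
By (Sp2), $w$ is bounded modulo the centre. Since $wU\in\cS(c/d)$, this bounds $c$.
\end{proof}

\subsection{Prescribed local characters}
Suppose now that $K\subset B$, that $S$ contains the primes dividing $D_K$, and that $\cO_{K,\ell}\subset M_2(\Z_\ell)$ for $\ell\notin S$. Then $\Z_\ell^2$ is free of rank one over $\cO_{K,\ell}$.

From now on, $\Omega_\ell$ is the set of lines which are not stable under $\cO_K$. Thus $\Omega(c)$ consists of the lattices in $\cS(c)$ whose ring of multipliers has conductor $c$. The group $H_c$ acts simply transitively on $\Omega(c)$. Choose $h_{\ell^n}\in\Omega(\ell^n)$ compatibly with taking parents, and put $h_c=\prod_{\ell^n\|c}h_{\ell^n}$.

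Siblings in $\Omega(\ell^n)$ differ by an element of $\ker(H_{\ell^n}\to H_{\ell^{n-1}})$. So the alternating sum of the vertices of a box in $\Omega(c)$ has the form
\begin{equation}\label{partial}
\partial h_c,\qquad\partial=\sigma\prod_{\ell\mid c}(1-\sigma_\ell),\quad\sigma\in H_c,\quad\sigma_\ell\in\ker(H_c\to H_{c/\ell}).
\end{equation}

\begin{lm}\label{span}
Let $\ell\notin S$, and let $v:\mathbf P^1(\F_\ell)\to\ol\F_p$ be non-constant. The span of the $\GL_2(\F_\ell)$-translates of $v$ contains the difference of the indicator functions of any two points.
\end{lm}

\begin{proof}
After a translation, $v$ is non-constant on the affine line. As $\ell\neq p$, we may decompose $v$ under the unipotent subgroup fixing $\infty$. The span therefore contains a non-trivial additive character of $\F_\ell$, extended by zero at $\infty$. The diagonal torus supplies all the other non-trivial characters. Together they span the functions on the affine line with sum zero. Double transitivity completes the proof.
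\end{proof}

\begin{thm}\label{chars}
There is $C_0$ with the following property. Let $d$ be square-free, and let $m\geq C_0d^5$ be prime to $d$. Let $\eta:H_d\to\ol\F_p^\times$ be a character which is non-trivial on $H_\ell$ for every $\ell\mid d$. Then there is $y\in\cS(m)$ such that
$$\sum_{\sigma\in H_d}\eta(\sigma)\varphi(y\,\sigma h_d)\neq0 .$$
\end{thm}

\begin{proof}
Put $\psi(x)=\sum_\sigma\eta(\sigma)\varphi(x\sigma h_d)$. The coefficients of this sum form a product of non-constant functions on the sets $\cS(\ell)$, $\ell\mid d$. By Lemma \ref{span}, $D_d\varphi$ is a linear combination of translates of $\psi$ by $\prod_{\ell\mid d}U_\ell$. These translations preserve each component. By Proposition \ref{bias}, the support of $\psi$ therefore meets every component.

Let $U'$ be obtained from $U$ by replacing $U_\ell$ with $\cO_{K,\ell}^\times(1+\ell M_2(\Z_\ell))$ for each $\ell\mid d$. This group acts on $\psi$ by a character, so it preserves the support. It is full because the primes dividing $d$ are unramified in $K$. Its index in $U$ is at most $\prod_{\ell\mid d}\ell(\ell+1)\ll d^{9/4}$. So every $U'$-orbit in $X$ has measure $\gg d^{-9/4}$.

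Let $Z$ be the component containing the image of $\cS(m)$. Choose a $U'$-orbit $O_1\subset Z$ in the support of $\psi$, and let $O_0$ be the orbit of the identity. Put $F_0=1_{O_1}-E1_{O_1}$. The function $A_mF_0$ is constant on $O_0$, so $|A_mF_0(1)|\leq\mu(O_0)^{-1/2}\|A_mF_0\|$. By (Sp1),
$$A_m1_{O_1}(1)\geq\frac{\mu(O_1)}{\mu(Z)}-\frac{\tau(m)}{\sqrt m}\Big(\frac{\mu(O_1)}{\mu(O_0)}\Big)^{1/2}.$$
The right side is positive if $\tau(m)m^{-1/2}<(\mu(O_0)\mu(O_1))^{1/2}$. Since $\tau(m)m^{-1/2}\ll m^{-9/20}$, this holds for $m\geq C_0d^5$ with $C_0$ large. Then some $y\in\cS(m)$ lies in $O_1$, and $\psi(y)\neq0$.
\end{proof}

\section{Toric periods}

In this section we prove Theorem C.

Take $U=\widehat R^\times$, and let $S$ be the set of primes dividing $2pD_K\operatorname{disc}(R)$. By Lemma \ref{eigen}, the reduction $\ol\varphi$ is non-degenerate. For any character $\chi$ of $\Pic(\cO_c)$, primitive or not, put $P_c(\chi)=\sum_\sigma\chi(\sigma)\varphi(\sigma h_c)$. Our hypothesis on $c$ implies that $p\nmid|\Pic(\cO_c)|$, so Fourier inversion is valid modulo $\varpi$.

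Let $c$ be large. By Theorem \ref{boxes}, the function $\sigma\mapsto\ol\varphi(\sigma h_c)$ on $\Pic(\cO_c)$ is not killed by some operator $\partial$ as in \eqref{partial}. Hence $P_c(\chi)$ is a unit for some $\chi$ with $\chi(\sigma_\ell)\neq1$ for all $\ell\mid c$. This character has conductor $c$, which proves (1).

Let $c=dm$ be as in (2). There are $\prod_{\ell\mid d}(|H_\ell|-1)\geq\prod_{\ell\mid d}(\ell-2)$ characters $\eta$ as in Theorem \ref{chars}. For each of them, the point $y$ given by that theorem is a $\widehat K^\times$-translate of $h_{m'}$ for some $m'\mid m$. So $P_{dm'}(\chi)$ is a unit for some $\chi$ whose pullback to $H_d$ reduces to $\eta$. Distinct $\eta$ give distinct $\chi$.

It remains to pass to the primitive period. Suppose that $c'\mid c$ and that $\chi$ factors through $\Pic(\cO_{c'/\ell})$. Evaluate $T_\ell\varphi=a_\ell\varphi$ at $\sigma h_{c'/\ell}$, multiply by $\chi(\sigma)$ and sum over $\sigma$. This expresses $uP_{c'}(\chi)$ as an integral combination of periods of $\chi$ at smaller conductors, where $u$ divides $|H_c|$ and so is prime to $p$. By induction, $P_{dm'}(\chi)$ is an integral multiple of $P(\chi)$. Thus $P(\chi)$ is a unit, which proves (2).\qed

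\section{Non-triviality of the Abel-Jacobi image modulo $p$}

In \S5.1 we recall the classes $z_C$. In \S5.2 we compute them at $q$, and in \S5.3 we prove Theorems A and B.

\subsection{Generalised Heegner classes}
Let $Y=Y_1(N)$. Let $\cL$ be the $r$-th symmetric power of the $p$-adic Tate module of the universal elliptic curve, tensored with $\cO$. A subscript ``geom'' denotes base change to an algebraic closure. As $Y$ is affine, a finite set $\Sigma$ of its points has a Gysin sequence
\begin{equation}\label{gysin}
0\to H^1(Y_{\rm geom},\cL)(1)\to H^1((Y-\Sigma)_{\rm geom},\cL)(1)\to\bigoplus_{s\in\Sigma}\cL_s\to0 .
\end{equation}
We let $T_\ell$ act covariantly. On the last term, it pushes a vector forward along the $\ell+1$ isogenies of degree $\ell$.

Let $T$ be the largest torsion-free quotient of the first term on which $T_\ell=a_\ell(f)$ for all $\ell\nmid Np$. It is a lattice in a twist of the Galois representation of $f$, by a character whose reduction has conductor dividing $Np$. So $\ol T$ satisfies (irr), and $\mathrm{Frob}_q^2$ acts trivially on $\ol T$.

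The curve $A/L$ has good reduction outside $N$, since it defines a point of $Y$ with integral $j$-invariant. The module $\Sym^rT_pA\otimes\cO$ has $r+1$ saturated eigenlines for the complex multiplication. Let $v_j$ generate the $j$-th one. Let $\psi_j$ be the character of $\Gal(\ol\Q/L)$ on this line, and put $T_j=T\otimes\psi_j^{-1}$.

Let $C\subset A$ be cyclic of order $c$ prime to $Np$. Take for $\Sigma$ the point $A/C$, with its induced level structure. Push \eqref{gysin} out to $T$, and pull it back to the line spanned by the image of $v_j$. The class of the resulting extension is
$$z_C\in H^1(L_c,T_j).$$
Up to a non-zero constant, it is the $(f,j)$-component of the \'etale Abel-Jacobi image of the generalised Heegner cycle attached to $A\to A/C$ (\cite[\S3]{BDP}). For $r=0$ it is the Kummer class of the Heegner point. By transport of structure, $\sigma z_C=z_{\sigma C}$ for $\sigma\in H_c$.

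The field $L_c(A[p])$ is abelian over $K$, while $\ol T$ is absolutely irreducible over $K$. Hence $H^0(L_c,\ol T_j)=0$, and $H^1(L_c,T_j)$ is torsion-free.

\subsection{Supersingular reduction}
The prime $q$ is inert in $K$ and $q\equiv-1\pmod{Np}$. Let $k=\F_{q^2}$, with Frobenius $\mathrm{Fr}$. Every supersingular elliptic curve has a model over $k$ with Frobenius endomorphism $-q$. So the set $\Sigma$ of supersingular points of $Y_k$ consists of $k$-rational points, and $\mathrm{Fr}$ acts trivially on each stalk $\ol\cL_s$.

Consider \eqref{gysin} modulo $\varpi$ for this set. Given $v$ in the last term, choose a lift $\tilde v$, and let
$$\Phi(v)\in\ol T$$
be the image of $(\mathrm{Fr}-1)\tilde v$. It does not depend on the lift, because $\mathrm{Fr}$ acts trivially on $\ol T$. The sequence is Hecke equivariant, so $\Phi(T_\ell v)=a_\ell(f)\Phi(v)$ for $\ell\nmid Npq$.

We use the following case of a theorem of Ihara \cite{I}.

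\begin{thm}[Ihara]
Let $n\geq3$ and $q\equiv-1\pmod n$. Let $X'/k$ be a component of the complete modular curve of full level $n$. Every finite \'etale cover of $X'$ in which all supersingular points split completely is trivial.
\end{thm}

\begin{lm}\label{nonzero}
The map $\Phi$ is non-zero.
\end{lm}

\begin{proof}
By Poincar\'e duality, $\ol T^\vee$ is a subspace of $H^1_c(Y_{\rm geom},\ol\cL^\vee)$. Let $Y'$ be the open modular curve of full level $Np$, and let $\Delta$ be the Galois group of $Y'\to Y$. The sheaf $\ol\cL$ is constant on $Y'$. We claim that the composite
$$\ol T^\vee\to H^1(Y_{\rm geom},\ol\cL^\vee)\to H^1(Y'_{\rm geom},\ol\cL^\vee)$$
is injective. This can be checked in characteristic zero. The kernel of $H^1_c\to H^1$ is a quotient of the boundary cohomology in degree zero. The kernel of the second map is $H^1(\Delta,H^0(Y'_{\rm geom},\ol\cL^\vee))$. The cusps and components of $Y'$ are defined over $\Q(\mu_{Np})$, so $\Gal(\ol\Q/\Q(\mu_{Np}))$ acts trivially on both kernels. It acts irreducibly on the plane $\ol T^\vee$, and the claim follows.

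Suppose that $\Phi=0$. Dualising \eqref{gysin}, we see that each $\xi\in\ol T^\vee$ lifts to an $\mathrm{Fr}$-invariant class in $H^1_c((Y-\Sigma)_{\rm geom},\ol\cL^\vee)$. This class descends to $H^1_c((Y-\Sigma)_k,\ol\cL^\vee)$. On each component of the compactification of $Y'_k$, its pullback defines an \'etale torsor under a constant group, trivial at every supersingular point. By Ihara's theorem the torsor is trivial. So $\xi$ maps to zero in $H^1(Y'_{\rm geom},\ol\cL^\vee)$, contrary to the claim.
\end{proof}

Fix a place of $\ol\Q$ above $q$. The ideal $q\cO_K$ has the generator $-q\equiv1\pmod{\mathfrak N}$, so it splits completely in $L$. The reduction of $A$ is supersingular. Its Frobenius endomorphism generates $q\cO_K$ and is congruent to $1$ modulo $\mathfrak N$. As $N\geq5$, it equals $-q$. In particular, every subgroup of order prime to $q$ is rational over the completion, and $\ol\psi_j(\mathrm{Fr})=1$.

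Let $B$ be the endomorphism algebra of this reduction; it contains $K$. By the uniformisation of Deuring and Serre, the points of $\Sigma$ equipped with a full level $p$ structure form a set $X/U$ as in \S2.1. Here $S$ is the set of primes dividing $M$, and the identity corresponds to $A$. For $\ell\notin S$ we identify $\Z_\ell^2$ with $T_\ell A$, so that the hypotheses of \S3.3 hold. The set $\cS(c)$ becomes the set of cyclic subgroups $C\subset A$ of order $c$, and the image of $C$ in $X/U$ is the reduction of $A/C$.

The level $p$ structure of a point $x\in X/U$ transports $\ol v_j$ to a vector $v_j(x)$ in the stalk of $\ol\cL$. Put
$$\varphi(x)=\Phi(v_j(x))\in\ol T\otimes\ol\F_p .$$

\begin{prop}\label{loc}
The function $\varphi$ is non-degenerate. For $c$ prime to $M$ and $C\in\cS(c)$, the class $\ol z_C$ is unramified at the chosen place and $\ol z_C(\mathrm{Fr})=\varphi(C)$.
\end{prop}

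\begin{proof}
Since $p>r$, the representation $\Sym^r$ of $\GL_2(\F_p)$ is absolutely irreducible. So as the level $p$ structure varies, the vectors $v_j(x)$ span each stalk. By Lemma \ref{nonzero}, $\varphi\neq0$. Moreover $T_\ell\varphi=a_\ell(f)\varphi$ for $\ell\notin S$. Thus $\varphi$ is non-degenerate by Lemma \ref{eigen}.

The point $A/C$ extends to a section of $Y$ over the Witt vectors of $k$, and $\cL$ is tamely ramified at the cusps. The Gysin sequence of this section is therefore compatible with specialisation, which gives the second assertion.
\end{proof}

\subsection{Non-triviality}

\begin{proof}[Proof of Theorem A]
Let $c>c_0$. Apply Theorem \ref{boxes} with $g=1$. By Proposition \ref{loc}, there is an operator $\partial$ as in \eqref{partial} with $\partial\ol z_c\neq0$. This operator kills every class defined over one of the fields $L_{c/\ell}$, which proves (1).

The class $\partial z_c$ is non-zero in a torsion-free module. After extending scalars,
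$$|H_c|\,\partial z_c=\sum_\chi\chi(\sigma)\prod_{\ell\mid c}(1-\chi(\sigma_\ell))\,z_\chi .$$
Only primitive characters contribute to the sum. So one of them has $z_\chi$ non-torsion, which proves (2). If $p\nmid|H_c|$, the left side is non-zero modulo $\varpi$, and hence so is one of the terms. This proves (3).
\end{proof}

\begin{proof}[Proof of Theorem B]
Let $\Pi$ be the Sylow $p$-subgroup of $H_d$. The algebra $\ol\F_p[H_d]$ is a product of local algebras isomorphic to $\ol\F_p[\Pi]$, indexed by the characters $\eta:H_d\to\ol\F_p^\times$. The factor indexed by $\eta$ has a unique minimal ideal, spanned by $\sum_\sigma\eta(\sigma)\sigma$.

Suppose that $\eta$ is non-trivial on every $H_\ell$. By Theorem \ref{chars} and Proposition \ref{loc}, this element fails to kill some $\ol z_C\in\cH_c$. The corresponding factor then embeds in $\cH_c$. Let $\Pi_\ell$ be the Sylow $p$-subgroup of $H_\ell$. Summing over these $\eta$ gives
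$$\dim\cH_c\geq\prod_{\ell\mid d}\big(|H_\ell|-|\Pi_\ell|\big).$$
As $|H_\ell|=\ell\pm1$ is even and $p$ is odd, each factor is at least $(\ell-1)/2$.

For the density statement, let $\epsilon<1/8$ and let $x$ be large. By Brun's sieve, all but $O(\epsilon x)+o(x)$ integers $c\leq x$ exceed $x^{7/8}$ and are exactly divisible by a prime $d\in[3x^\epsilon,x^{1/8}]$. For such $c$ we have $c/d\geq x^{3/4}\geq C_0d^5$. If $c$ is prime to $M$, it follows that $\dim\cH_c\geq(d-1)/2\geq c^\epsilon$.

Finally, let $c$ be square-free with prime factors $c^{o(1)}$. Its largest divisor $d\leq(c/C_0)^{1/6}$ equals $c^{1/6-o(1)}$, and $\prod_{\ell\mid d}(\ell-1)/2=d^{1-o(1)}$.
\end{proof}

\begin{thebibliography}{BDP}
\bibitem[BDP]{BDP} M. Bertolini, H. Darmon and K. Prasanna, \emph{Generalized Heegner cycles and $p$-adic Rankin $L$-series}, Duke Math. J. 162 (2013).
\bibitem[Bu1]{Bu1} A. Burungale, \emph{On the non-triviality of the $p$-adic Abel-Jacobi image of generalised Heegner cycles modulo $p$, I: modular curves}.
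\bibitem[Bu2]{Bu2} A. Burungale, \emph{On the non-triviality of the $p$-adic Abel-Jacobi image of generalised Heegner cycles modulo $p$, II: Shimura curves}, arXiv (2015).
\bibitem[BHT]{BHT} A. Burungale, H. Hida and Y. Tian, \emph{Horizontal variation of Tate-Shafarevich groups}, preprint (2017).
\bibitem[BS]{BS} A. Burungale and H.-S. Sun, \emph{Quantitative non-vanishing of Dirichlet $L$-values modulo $p$}, Math. Ann. 378 (2020).
\bibitem[CST]{CST} L. Cai, J. Shu and Y. Tian, \emph{Explicit Gross-Zagier and Waldspurger formulae}, Algebra Number Theory 8 (2014).
\bibitem[COU]{COU} L. Clozel, H. Oh and E. Ullmo, \emph{Hecke operators and equidistribution of Hecke points}, Invent. Math. 144 (2001).
\bibitem[C]{C} C. Cornut, \emph{Mazur's conjecture on higher Heegner points}, Invent. Math. 148 (2002).
\bibitem[I]{I} Y. Ihara, \emph{On modular curves over finite fields}, in Discrete subgroups of Lie groups and applications to moduli (Bombay, 1973), Oxford Univ. Press, 1975.
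\bibitem[JK]{JK} D. Jetchev and B. Kane, \emph{Equidistribution of Heegner points and ternary quadratic forms}, Math. Ann. 350 (2011).
\bibitem[LPS]{LPS} A. Lubotzky, R. Phillips and P. Sarnak, \emph{Ramanujan graphs}, Combinatorica 8 (1988).
\bibitem[MV]{MV} P. Michel and A. Venkatesh, \emph{Heegner points and non-vanishing of Rankin/Selberg $L$-functions}, Clay Math. Proc. 7 (2007).
\bibitem[T]{T} N. Templier, \emph{A nonsplit sum of coefficients of modular forms}, Duke Math. J. 157 (2011).
\bibitem[V]{V} V. Vatsal, \emph{Special values of anticyclotomic $L$-functions}, Duke Math. J. 116 (2003).
\bibitem[Z]{Z} X. Zhang, \emph{Strengthenings of Mazur's conjecture for higher Heegner points}, arXiv:2602.07210.
\end{thebibliography}

\end{document}
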